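\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\ra}{\rightarrow}
\newcommand{\qf}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\newtheorem{ques}[prop]{Question}

\numberwithin{equation}{section}

\title[Real quadric threefold bundles]{Rationality of real intersections
of two quadrics via quadric threefold bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the Hassett--Koll\'ar--Tschinkel rationality
criterion for real four-dimensional intersections of two quadrics.
It applies to all real fourfolds fibered in quadrics over the
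projective line.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $X$ be a smooth projective real variety that becomes rational over
the complex numbers. Can its rationality over $\bR$ be read off from
the manifold $X(\bR)$? This manifold must be nonempty and connected.
For curves nothing more is needed, and Comessatti \cite{Com} proved the
same for surfaces. Threefolds behave differently: an intersection of two
quadrics in $\bP^5$ is rational only when it contains a real line
\cite{HT,BW}, and connectedness does not provide one. One dimension
higher, Hassett, Koll\'ar, and Tschinkel found that the topology is
again decisive.

\begin{theo}[{\cite[Th.~1.1]{HKT}}]
\label{theo:main}
Let $X\subset \bP^6$ be a smooth real complete intersection of two
quadrics. Then $X$ is rational over $\bR$ precisely when its real locus
is nonempty and connected.
\end{theo}

Their proof starts from Krasnov's isotopy classification \cite{Kra}.
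Theorems of Witt and Amer produce a real line in all but three of the
classes with nonempty connected real locus. For those three, they
compute the action of complex conjugation on the middle cohomology,
described by Reid \cite{Reid}, and locate planes or quadric surfaces in
special position. Each of the three classes then has its own rationality
construction. Ji and Suzuki \cite{JS} later proved an analogous
criterion for Fano schemes of linear subspaces; for the fourfold itself
they rely on \cite{HKT}.

In this paper, we keep two of the ingredients of \cite{HKT}: Witt's
theorem, and the fibration in quadrics obtained by projecting from a
point \cite[Th.~3.2]{CTSSD}. No isotopy classification, cohomology, or
special subvarieties are needed, and we obtain a more general statement.

\begin{theo}
\label{theo:bundle}
Let $X$ be a smooth irreducible projective real variety whose function
field is that of a smooth quadric threefold over $\bR(t)$. Then $X$ is
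rational over $\bR$ precisely when $X(\bR)$ is nonempty and connected.
\end{theo}

This answers, in relative dimension three, a question on real quadric
bundles discussed by Colliot-Th\'el\`ene and Pirutka \cite[\S 1.2]{CTP}.

The point is that the birational type of a quadric threefold over
$\bR(t)$ depends only on which of its real fibers have real points.
Namely, it is birational to
$$
1+x^2+y^2+f(t)(z^2+w^2)=0
$$
for \emph{any} $f$ that is negative exactly at those fibers, with finitely
many exceptions. When $X(\bR)$ is connected, they lie over an arc or over
all of $\bP^1(\bR)$. For an arc we may take $f$ of degree one, and then
we solve for $t$. The change of variables that leads to this equation is
borrowed from the theory of Pfister neighbors \cite{AO,Tot};
see Remark~\ref{rema:Pfister}.

Section~\ref{sect:back} collects standard facts on real loci,
projections, and quadratic forms. We derive the equation above in
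Section~\ref{sect:con} and prove both theorems in
Section~\ref{sect:app}. Other dimensions are discussed in
Section~\ref{sect:ext}.

\section{Background}
\label{sect:back}

Throughout, $K=\bR(t)$, and real loci carry the Euclidean topology.
`Almost all' means all but finitely many.

\subsection{Real loci}
\label{subsect:loci}

Let $V$ be a smooth irreducible real variety, so that $V(\bR)$ is empty
or a manifold of dimension $\dim(V)$. The real points of a closed
subvariety of codimension $r$ form a finite union of submanifolds of
codimension at least $r$. Hence, for a dense Zariski open $U\subset V$:
\begin{itemize}
\item $U(\bR)$ is dense in $V(\bR)$;
\item $U(\bR)$ is connected if $V(\bR)$ is connected and $V\setminus U$
has codimension at least two.
\end{itemize}
The following is the usual argument for the birational invariance of
connectedness; compare \cite[Th.~3.4.12]{BCR}.

\begin{lemm}
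\label{lemm:conn}
Assume that $V(\bR)$ is nonempty and connected. Let $\phi:V_0\ra W$ be a
morphism from a dense Zariski open $V_0\subset V$ to a projective real
variety. Then the closure of $\phi(V_0(\bR))$ in $W(\bR)$ is nonempty and
connected.
\end{lemm}

\begin{proof}
Extend $\phi$ to an open $U\supset V_0$ whose complement has codimension
at least two. The set $\phi(U(\bR))$ is nonempty and connected, and
$\phi(V_0(\bR))$ is dense in it.
\end{proof}

\subsection{Projection from a point}

We include a proof of the case of \cite[Th.~3.2]{CTSSD} that we need.

\begin{prop}
\label{prop:proj}
If a smooth real complete intersection of two quadrics $X\subset \bP^6$
has a real point, then its function field is that of a smooth quadric
threefold over $K$.
\end{prop}

\begin{proof}
Place the point at $[1:0:\cdots:0]$. Since $X$ is smooth there, we may
choose coordinates in which its equations are
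$$
F=x_0x_1+F_0(x_1,\ldots,x_6),\qquad G=x_0x_2+G_0(x_1,\ldots,x_6).
$$
Define a quadratic form in five variables over $K$ by
$$
q(x_1,x_3,\ldots,x_6)=(tF_0-G_0)(x_1,tx_1,x_3,\ldots,x_6).
$$
In the chart $x_1=1$, write $t=x_2$ and use $F=0$ to eliminate $x_0$. The
remaining equation of $X$ is $q(1,x_3,\ldots,x_6)=0$. As $X$ is
irreducible, it suffices to check that $q$ is nondegenerate.

Put $y=tx_1-x_2$. Then $tF_0-G_0=q+\ell y$ for a linear form $\ell$ not
involving $x_0$, so
$$
tF-G=(x_0+\ell)y+q
$$
is the orthogonal sum of a hyperbolic plane and $q$. Let $A$ and $B$ be
the symmetric matrices of $F$ and $G$. If $q$ were degenerate, we would
have $(tA-B)v=0$ for some nonzero $v\in \bR[t]^7$. Differentiating in $t$
and multiplying by $v^T$ gives $v^TAv=0$, whence $v^TBv=0$. Any nonzero
value of $v$ is then a point of $X$ where $dF$ and $dG$ are dependent,
contradicting smoothness.
\end{proof}

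\subsection{Quadratic forms over $\bR(t)$}
\label{subsect:Witt}

From now on, forms are nondegenerate, and $\qf{a_1,\ldots,a_n}$ stands
for $\sum a_ix_i^2$. Determinants are taken modulo squares. A form $q$
over $K$ specializes to a nondegenerate real form $q_c$ for almost all
$c\in\bR$; let $\nu_q(c)$ be the number of negative squares in $q_c$.
Diagonalizing $q$ shows that $\nu_q$ is locally constant outside a finite
set.

\begin{theo}[Witt {\cite[Satz~22]{Witt}}]
\label{theo:Witt}
A form $q$ over $K$ in at least three variables is isotropic if $q_c$ is
indefinite for almost all $c\in \bR$.
\end{theo}

We use this through its standard consequence:

\begin{coro}
\label{coro:Witt}
Two forms $q,q'$ over $K$ of the same dimension and determinant are
isometric if $\nu_q(c)=\nu_{q'}(c)$ for almost all $c\in\bR$.
\end{coro}

\begin{proof}
This is clear in dimension one. In higher dimensions, write
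$q'=\qf{a}\perp q_1'$. For almost all $c$, the form $q_c$ takes the value
$a(c)$, because $q'_c$ does. Thus $q\perp\qf{-a}$ is isotropic by
Theorem~\ref{theo:Witt}, and so $q$ represents $a$. Write
$q\simeq\qf{a}\perp q_1$ and apply induction to $q_1$ and $q_1'$.
\end{proof}

\section{A birational construction}
\label{sect:con}

\begin{prop}
\label{prop:key}
Let $Q=\{q=0\}\subset\bP^4_K$ be a smooth quadric. Suppose that
$f\in K^{\times}$ satisfies, for almost all $c\in\bR$,
$$
f(c)>0 \quad\Longleftrightarrow\quad q_c \text{ is definite}.
$$
Then $Q$ is birational over $K$ to the affine quadric
\begin{equation}
\label{eqn:model}
1+x^2+y^2+f\,(z^2+w^2)=0.
\end{equation}
\end{prop}

\begin{proof}
Since $q$ has odd dimension, we may rescale it to have determinant $1$.
Then $\nu_q(c)\in\{0,2,4\}$ for almost all $c$, and $q_c$ is definite
exactly when $\nu_q(c)=0$. Choose a polynomial $g$, a signed product of
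linear factors, that is negative where $\nu_q=4$ and positive elsewhere,
with finitely many exceptions. Consider the forms
$$
q_1=\qf{1,f,f,g,g},\qquad q_2=\qf{1,1,f,f,g},\qquad
q_3=g\cdot\qf{1,1,1,f,f},
$$
of determinants $1$, $g$, and $g$. At almost every $c$, one of the
following rows applies:
$$
\begin{array}{c|cc|ccc}
\nu_q & f & g & \nu_{q_1} & \nu_{q_2} & \nu_{q_3}\\
\hline
0 & + & + & 0 & 0 & 0\\
2 & - & + & 2 & 2 & 2\\
4 & - & - & 4 & 3 & 3
\end{array}
$$
Corollary~\ref{coro:Witt} yields $q\simeq q_1$ and $q_2\simeq q_3$.
Since (\ref{eqn:model}) is an affine chart of $\{q_3=0\}$, it remains to
show that $\{q_1=0\}$ and $\{q_2=0\}$ are birational over $K$.

Use complex notation $u=x+iy$ and $v=z+iw$ on $\bA^4$, with
$|u|^2=x^2+y^2$ and $|v|^2=z^2+w^2$. The two quadrics have affine charts
$$
1+f|u|^2+g|v|^2=0 \qquad\text{and}\qquad |v|^2+f|u|^2+g=0.
$$
Taking real and imaginary parts in
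$$
(u,v)\mapsto (u/v,\,1/v)
$$
gives an involution of $\{|v|^2\neq0\}\subset\bA^4$, defined over $\bR$.
It transforms the first equation into the second, divided by $|v|^2$.
\end{proof}

\begin{rema}
\label{rema:Pfister}
The forms $q_1$ and $q_2$ are both neighbors of the Pfister form
$\qf{1,1}\otimes\qf{1,f}\otimes\qf{1,g}$. Birational maps between Pfister
neighbors, built from the multiplicativity of norms as above, are well
known; see Ahmad and Ohm \cite{AO} and Totaro \cite{Tot}. What we exploit
is that over $\bR(t)$ every five-dimensional form is such a neighbor, and
that its Pfister form records only where it is definite.
\end{rema}

\section{Application of the construction}
\label{sect:app}

\subsection{Proof of Theorem~\ref{theo:bundle}}

Suppose that $X$ is rational, and let $\phi$ be an isomorphism from a
dense open subset of $\bP^4$ onto an open subset of $X$. The image of the
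real points is dense in $X(\bR)$, which is therefore nonempty and
connected by Lemma~\ref{lemm:conn}.

Conversely, suppose that $X(\bR)$ is nonempty and connected. Write
$\bR(X)=K(Q)$, where $Q$ is defined by $q=\qf{a_1,\ldots,a_5}$ with
$a_j\in\bR[t]$. Let $T\subset \bA^1$ be the complement of the zeros of
the $a_j$. The variety
$$
Y=\Big\{\sum a_j(t)x_j^2=0\Big\}\subset T\times\bP^4
$$
is smooth and irreducible, and has a dense open subset $Y_0$ isomorphic
to an open subset of $X$. The image of $Y(\bR)$ under $t$ is
$$
\{c\in T(\bR): q_c \text{ is indefinite}\},
$$
a finite union of open intervals. Let $\Sigma$ be its closure in the
circle $\bP^1(\bR)$. For almost all $c$, the form $q_c$ is definite
exactly when $c\notin\Sigma$.

Since $Y_0(\bR)$ is dense in $Y(\bR)$, the set $\Sigma$ is also the
closure of $t(Y_0(\bR))$. Lemma~\ref{lemm:conn}, with $V=X$, shows that
$\Sigma$ is nonempty and connected. Thus it is the whole circle or a
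closed arc with distinct endpoints.

If $\Sigma$ is the whole circle, apply Proposition~\ref{prop:key} with
$f=-1$. Equation (\ref{eqn:model}) becomes $(x+z)(x-z)=w^2-y^2-1$, so
$$
\bR(X)=\bR(t,x-z,y,w).
$$

If $\Sigma$ is an arc, choose a real fractional linear transformation
$f(t)$ taking it onto $[-\infty,0]$. Then $K=\bR(f)$, and
Proposition~\ref{prop:key} applies to $f$. Equation (\ref{eqn:model})
reads
$$
f=-\frac{1+x^2+y^2}{z^2+w^2},
$$
so
$$
\bR(X)=\bR(x,y,z,w).
$$

In either case $\bR(X)$, which has transcendence degree four, is generated
over $\bR$ by four elements. Hence $X$ is rational. \qed

\subsection{Proof of Theorem~\ref{theo:main}}

Each of the two conditions in the statement implies that
$X(\bR)\neq\emptyset$. Proposition~\ref{prop:proj} then shows that
Theorem~\ref{theo:bundle} applies to $X$. \qed

\begin{rema}
By \cite[\S 5.2]{HKT}, the three isotopy classes $(5)$, $(1,2,4)$, and
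$(1,3,3)$ treated separately there are those for which $\Sigma$ is an arc.
They differ in how the signature of $q_c$ varies along $\Sigma$. That
information enters our argument only through $g$, which is absent from
(\ref{eqn:model}).
\end{rema}

\section{Extensions and other dimensions}
\label{sect:ext}

Theorem~\ref{theo:bundle} places no restriction on the number or type of
the singular fibers. For example, a smooth real hypersurface of bidegree
$(d,2)$ in $\bP^1\times\bP^4$, with $d\ge1$, is rational as soon as its
real locus is nonempty and connected.

The same criterion holds for conic bundles over $\bP^1$ \cite{Com}. It
fails for quadric surface bundles, as intersections of two quadrics in
$\bP^5$ show; see \cite[Th.~36 and \S 11.4]{HT} and \cite[\S 1.2]{CTP}.
Our argument does not decide the case of relative dimension five, which
includes the sixfolds of isotopy class $(1,3,5)$ left open in
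\cite[\S 6.2]{HKT}.

\begin{ques}
Let $X$ be a smooth projective real variety birational to a quadric bundle
over $\bP^1$, with smooth generic fiber of odd dimension at least five.
If $X(\bR)$ is nonempty and connected, must $X$ be rational over $\bR$?
\end{ques}

\end{document}
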